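\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\HH}[2]{\big(H_{#1}^{#2}\big)}
\newcommand{\ex}[2]{\pi_{#1}^{#2}}
\newcommand{\exq}[2]{\pi_{#1}^{\prime\,#2}}
\DeclareMathOperator{\Cp}{Cap}

\title[Stability of the elliptic Harnack inequality]
{Stability of the elliptic Harnack inequality \\ for Markov chains with arbitrary long jumps}
\author{Claude}
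\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the elliptic Harnack inequality for a symmetric Markov chain on a graph is stable under bounded multiplicative changes of the jump kernel. Apart from the usual condition of controlled weights, nothing is assumed about the kernel, the volume growth or the scaling. This extends the theorem of Barlow and Murugan from nearest-neighbour walks to nonlocal ones. We also show that the two chains have comparable Green functions. The proof rests on a self-improving scheme for the upper bound.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the robustness of the elliptic Harnack inequality for symmetric Markov chains with jumps of unbounded length. The model result is Moser's theorem \cite{Mos61}. Non-negative solutions of $\operatorname{div}(A\nabla h)=0$ in a Euclidean ball $B(x,2r)$ satisfy
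\begin{align}\label{eq:moser}
\sup_{B(x,r)}h\le C\inf_{B(x,r)}h,
\end{align}
where $C$ depends on $A$ only through its ellipticity bounds. Littman, Stampacchia and Weinberger \cite{LSW63} deduced that, away from the boundary, the Green function of such an operator is comparable to that of the Laplacian.

\medskip

Moser's proof uses Euclidean volume growth and the Sobolev and Poincar\'e inequalities. For a long time it was unknown whether \eqref{eq:moser} survives a bounded change of the coefficients when it is the only information available on the reference operator. Barlow and Murugan \cite{BM18} proved that it does, for diffusions and for nearest-neighbour random walks.

\medskip

For jump processes, stability is known under additional hypotheses that tie the jump kernel to a doubling measure and a scale function, see \cite{CKW19}. To our knowledge the question has remained open without such hypotheses. We answer it for Markov chains on graphs. Two features separate this case from the local one. The kernel may be concentrated on thin sets such as coordinate axes, so that it has no useful pointwise bounds. Moreover, the chain may typically leave a ball by a jump much longer than the radius. Its Green function can then be far smaller than the inverse capacity of the ball.

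\subsection*{Main results}
Let $V$ be an infinite connected graph with graph distance $d$, and put $B(x,r)=\{y:d(x,y)\le r\}$. A \emph{jump kernel} is a symmetric function $J:V\times V\to[0,\infty)$ that vanishes on the diagonal and satisfies $0<J(x):=\sum_yJ(x,y)<\infty$. We assume that the weights are controlled: for some $p_0>0$,
\begin{align}\label{P}
J(x,y)\ge p_0J(x)\qquad\text{whenever }d(x,y)=1.\tag{P}
\end{align}
In particular, balls are finite. Let $X$ be the Markov chain with transition probabilities $J(x,y)/J(x)$, and let
\[
Lf(x)=\sum_yJ(x,y)\big(f(y)-f(x)\big).
\]
We say that $J$ satisfies the elliptic Harnack inequality with constant $C_H$ if, for all $x\in V$, $r>0$ and $h:V\to[0,\infty)$ with $Lh=0$ in $B(x,2r)$,
\begin{align}\label{EHI}
\max_{B(x,r)}h\le C_H\min_{B(x,r)}h.\tag{EHI}
\end{align}
Let $\kappa\ge1$ and let $J'$ be a second jump kernel with
\begin{align}\label{eq:comp}
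\kappa^{-1}J\le J'\le\kappa J.
\end{align}
Objects defined by $J'$ carry a prime.

\begin{theorem}\label{theo:main}
Suppose $J$ satisfies \eqref{P} and \eqref{EHI}, and $J'$ satisfies \eqref{eq:comp}. Then $J'$ satisfies \eqref{EHI} with a constant that depends only on $C_H$, $p_0$ and $\kappa$.
\end{theorem}

For finite $D\subset V$, let $G_D(x,y)$ be the Green function, i.e., the kernel of the inverse of $-L$ on functions that vanish outside $D$. Theorem~\ref{theo:main} is a consequence of the following nonlocal version of \cite{LSW63}.

\begin{theorem}\label{theo:green}
Under the same assumptions there is $C=C(C_H,p_0,\kappa)$ such that
\begin{align}\label{eq:green}
C^{-1}G_D(x,y)\le G'_D(x,y)\le C\,G_D(x,y)
\end{align}
for all finite $D\subset V$ and all $x,y$ with $B(x,10\,d(x,y))\subset D$.
\end{theorem}

Our method comes from the work of Kang and Kassmann \cite{KK21} on processes that diffuse in some coordinates and jump in the others, which builds on \cite{BGK09,KKK22}. They control the diffusive motion by a Davies estimate that is not sharp. They treat the jumps by summing the L\'evy system over dyadic shells. A rough upper bound, inserted into an exit time decomposition at both poles, then returns a better one. We follow this plan, with the short jumps in the role of the diffusion. The quantity that improves here is the constant in the bound $G'_D\le MG_D$, which passes from $M$ to $CM^{3/4}$.

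\subsection*{Extensions}
Write $\ex{x}{D}$ for the law of the first position outside $D$ of the chain started at $x$.

\begin{corollary}
Under the assumptions of Theorem~\ref{theo:main} the following holds.
\begin{itemize}
\item[(i)] For $w\notin B(x,10r)$ one has $\exq{x}{B(x,r)}(w)\le C\ex{x}{B(x,10r)}(w)$, and the same is true with the two chains interchanged.
\item[(ii)] If $X$ is transient, the Green functions of $X$ and $X'$ are comparable on $V\times V$.
\item[(iii)] Every non-negative solution of $L'h=0$ in $V$ is constant.
\end{itemize}
\end{corollary}

\begin{proof}
Part (i) follows from \eqref{eq:green} and the first formula in \eqref{eq:levy} below. For (ii) let $D\uparrow V$. For (iii) apply Theorem~\ref{theo:main} to $h-\inf h$.
\end{proof}

Our induction starts at the scale of one edge. We make no claim about continuous state spaces, where a different starting point would be needed.

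\subsection*{Notation}
A measure is a non-negative function $\mu$ on $V$. We write $|\mu|$ for its total mass and $\ip{\mu}{f}=\sum_x\mu(x)f(x)$. We set $\tau_D=\min\{m\ge0:X_m\notin D\}$ and $T_S=\tau_{V\setminus S}$. When these times are attached to $X'$, they refer to that chain. An \emph{edge} is an unordered pair $\{z,w\}$ with $J(z,w)>0$, and its length is $d(z,w)$. We put
\[
Jf(z)=\sum_wJ(z,w)f(w),\qquad J_\ell f(z)=\sum_{w:\,d(z,w)>\ell}J(z,w)f(w).
\]
Conditions \eqref{P}, \eqref{EHI} and \eqref{eq:comp} are assumed throughout, and $D$ is always finite. Unless indicated otherwise, constants $c,C>0$ depend only on $C_H,p_0,\kappa$. ``$M$ is large'' means that $M$ exceeds such a constant.

\subsection*{Related results}
The Liouville property is not stable under bounded changes of the weights \cite{Lyo87}. For the Harnack inequality in the local case, partial results were obtained in \cite{Bar05,Bas13} before the solution in \cite{BM18}, see also \cite{BCM20}. The proof in \cite{BM18} constructs a doubling measure adapted to the operator and establishes Poincar\'e and cutoff energy inequalities for it. We construct no measure, so our argument is different even for nearest-neighbour kernels.

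\medskip

For jump processes, stability of the \emph{parabolic} Harnack inequality is proved in \cite{BBK09,CKW20}. A recent stable characterization of stable-like heat kernel bounds is given in \cite{Mur26}. These results refer to a prescribed space-time scaling. The closest earlier work is \cite{CKW19}, mentioned above. Whether the elliptic inequality holds is delicate even for L\'evy processes. It can fail for stable processes with singular L\'evy measures \cite{BS07,BC10} and for isotropic unimodal processes \cite{MM}.

\medskip

Several of our tools are known. The chaining argument in Lemma~\ref{lem:reg}(i) follows \cite{Bar05}. Lemma~\ref{lem:hardy} is the Hardy inequality given by the square root of a supersolution, see \cite{KPP18}. The weighted energy estimate in Proposition~\ref{prop:davies} is of Agmon--Davies type \cite{Agm82,Dav87}, and its use on thin level sets is in the spirit of Landis \cite{Lan98}. Lemma~\ref{lem:entropy} is a variant of the logarithmic estimates of Moser and of Donsker and Varadhan \cite{DV75}.

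\subsection*{Organization of the article}
Section~\ref{sec:aux} contains near-diagonal estimates, consequences of \eqref{EHI} and the Davies estimate. In Section~\ref{sec:lower} we show that the upper bound in \eqref{eq:green} implies the lower bound. Section~\ref{sec:upper}, which does not use Section~\ref{sec:lower} until its last subsection, contains the iterative scheme for the upper bound and completes the proofs.

\section{Near-diagonal estimates and auxiliary results}\label{sec:aux}

We begin with elementary potential theory, for which \cite{Bar17} is a general reference. Let
\[
\cE(f,h)=\sum_{\{z,w\}}J(z,w)\big(f(z)-f(w)\big)\big(h(z)-h(w)\big),\qquad \cE(f)=\cE(f,f).
\]
The symmetric kernel $G_D(x,y)$ equals $J(y)^{-1}$ times the expected number of visits to $y$ before $\tau_D$. The potential $G_D\mu=\sum_yG_D(\cdot,y)\mu(y)$ attains its maximum on the support of $\mu$. The L\'evy system and the strong Markov property give
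\begin{align}\label{eq:levy}
\ex{x}{D}(w)=\sum_zG_D(x,z)J(z,w),\qquad G_D(x,\cdot)=G_U(x,\cdot)+G_D\ex{x}{U}
\end{align}
for $x\in D$, $w\notin D$ and $U\subset D$. A jump longer than $\ell$ leaves any ball of radius $\ell/2$ in which it starts. Hence, for $f\ge0$,
\begin{align}\label{eq:long}
G_{B(z,\ell/2)}(J_\ell f)(z)\le\ip{\ex{z}{B(z,\ell/2)}}{f}.
\end{align}

For $S\subset D$ there is a measure $e_S$ on $S$ with $G_De_S(x)=\bP^x(T_S<\tau_D)$. This potential minimizes $\cE$ among the functions that equal $1$ on $S$ and vanish outside $D$. The minimum is $\Cp_D(S)=|e_S|$, and it decreases as $D$ grows. From $\ip{\mu}{G_De_S}=\ip{e_S}{G_D\mu}$ we get
\begin{align}\label{eq:cap}
\mu(S)\le\Cp_D(S)\max_SG_D\mu,\qquad \Cp_D(S)\min_SG_D\mu\le|\mu|.
\end{align}
For $\lambda\ge0$ and $f$ vanishing outside $D$,
\begin{align}\label{eq:CS}
\cE(G_D\mu\wedge\lambda)\le\lambda|\mu|,\qquad \ip{\mu}{f}^2\le\ip{\mu}{G_D\mu}\,\cE(f).
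\end{align}
If $u=G_D(x,\cdot)$, the maximum principle in $\{u>\lambda\}$ yields
\begin{align}\label{eq:trunc}
u\le u\wedge\lambda+G_{\{u>\lambda\}}(x,\cdot).
\end{align}
All of this also holds for $J'$. On passing from $J$ to $J'$, the quantities $\cE(f)$, $\Cp_D(S)$ and $\ip{\mu}{G_D\mu}=\max_f\big(2\ip{\mu}{f}-\cE(f)\big)$ change at most by the factor $\kappa$.

\begin{lemma}\label{lem:hardy}
Let $\Phi\ge0$ be bounded, with $\Phi>0$ and $L\Phi\le0$ in $D$. For $z\in D$ put
\[
m_\Phi(z)=\sum_wJ(z,w)\Big(\sqrt{\Phi(w)/\Phi(z)}-1\Big)^2.
\]
Then $\ip{m_\Phi}{f^2}\le2\cE(f)$ for all $f$ vanishing outside $D$.
\end{lemma}

\begin{proof}
Let $t_{zw}=\sqrt{\Phi(w)/\Phi(z)}$. For $z,w\in D$ we have $2f(z)f(w)\le t_{zw}f(z)^2+t_{wz}f(w)^2$. Thus $\cE(f)\ge\sum_{z\in D}f(z)^2\sum_wJ(z,w)(1-t_{zw})$. Now use $2(1-t)=(t-1)^2+(1-t^2)$ and $\sum_wJ(z,w)(1-t_{zw}^2)\ge0$.
\end{proof}

\begin{lemma}\label{lem:near}
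If $r=d(x,y)$ and $B(x,r)\subset D$, then $C^{-1-r}\le G'_D(x,y)/G_D(x,y)\le C^{1+r}$.
\end{lemma}

\begin{proof}
If $h\ge0$ and $Lh(z)\le0$, then \eqref{P} gives $h(z)\ge p_0h(w)$ for each neighbour $w$ of $z$. Hence $p_0^rG_D(y,y)\le G_D(x,y)\le G_D(y,y)$. The same holds for $J'$ with $\kappa^{-2}p_0$ in place of $p_0$, and the two diagonal values are comparable.
\end{proof}

The next two lemmas concern the reference kernel only. For $r\ge1$ and $B(o,3r)\subset D$ define
\[
g_D(o,r)=\max\{G_D(o,o'):d(o,o')=\lfloor r\rfloor\}.
\]

\begin{lemma}\label{lem:reg}
Let $r\ge1$, $B(o,3r)\subset D$, $g=g_D(o,r)$ and $0<\eps\le1$.
\begin{itemize}
\item[(i)] $C_\eps^{-1}g\le G_D(z,w)\le C_\eps g$ for all $z,w\in B(o,r)$ with $1+d(z,w)\ge\eps r$.
\item[(ii)] Let $z\in B(o,r)$, $\eps r\le s\le r$ and $\pi=\ex{z}{B(z,s)}$. Then $G_D\pi\le C_\eps g$ on $B(o,r)$ and $\ip{\pi}{G_D\pi}\le C_\eps g$. Moreover, $\pi(S)\le C_\eps g\Cp_D(S)$ for $S\subset B(o,r)$.
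\item[(iii)] $g\Cp_D(B(o,r))\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $r<20/\eps$, this follows from \eqref{P} as in Lemma~\ref{lem:near}. Otherwise put $t=\lfloor\eps r/4\rfloor\ge5$. By \eqref{EHI} on balls of radius $t/5$, the function $G_D(z,\cdot)$ changes at most by a factor $C_\eps$ along any path in $B(o,2r)$ of length at most $2r$ that keeps distance at least $t/2$ from $z$.

We claim that $G_D(z,w_1)$ and $G_D(z,w_2)$ are comparable whenever $z,w_1,w_2\in B(o,r)$ and $d(z,w_i)\ge t$. Moving $w_i$ along a geodesic towards $z$, we may assume $d(z,w_i)=t$. If $d(w_1,w_2)\le t$, a geodesic from $w_1$ to $w_2$ keeps distance $t/2$ from $z$, and the claim follows. If $d(w_1,w_2)>t$, a geodesic from $z$ to $w_2$ keeps distance $t/2$ from $w_1$, and likewise with $w_1,w_2$ interchanged. Then both values are comparable to $G_D(w_1,w_2)$.

Given two pairs $(z,w)$ and $(z',w')$ as in (i), one of $z',w'$, say $z'$, has distance at least $t$ from $z$. By the claim, $G_D(z,w)$ and $G_D(z',w')$ are both comparable to $G_D(z,z')$.

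(ii) Fix $o'$ with $d(o,o')=\lfloor r\rfloor$. Every point has distance at least $\lfloor r\rfloor/2$ from $o$ or from $o'$. Since $B(o,r)$ is connected, it contains a point $w'$ with $d(z,w')=\lfloor s/2\rfloor$. We have $G_D\pi\le G_D(z,\cdot)$, so (i) gives the first bound at $w'$ and on $B(o,r)\setminus B(z,s/2)$. The function $G_D\pi$ is harmonic in $B(z,s)$. Therefore \eqref{EHI} extends the bound to $B(z,s/2)$, and $\ip{\pi}{G_D\pi}=G_D\pi(z)$. The last assertion follows from \eqref{eq:cap}.

(iii) By (i), $G_D(\delta_o+\delta_{o'})\ge cg$ on $B(o,r)$. Apply \eqref{eq:cap}.
\end{proof}

\begin{lemma}\label{lem:local}
Let $o,r,D,g,\eps$ be as in Lemma~\ref{lem:reg} and let $\eps r\le s\le r$. Let $\mu$ be a measure carried by $S\subset B(o,r)$ such that $G_{B(z,s)}\mu(z)\le a$ for all $z\in S$. Then $G_D\mu\le a+C_\eps g|\mu|$. If in addition $C_\eps g\Cp_D(S)\le1/2$, then
\[
|\mu|\le2a\Cp_D(S)\qquad\text{and}\qquad G_D\mu\le2a.
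\]
\end{lemma}

\begin{proof}
The first bound holds on $S$ by \eqref{eq:levy} and Lemma~\ref{lem:reg}(ii), and hence everywhere. By \eqref{eq:cap}, $|\mu|\le(a+C_\eps g|\mu|)\Cp_D(S)$, which gives the rest.
\end{proof}

We now introduce the condition on which the iteration acts. Let $M\ge2$ and $R\ge1$.

\medskip

\noindent$\HH{M}{R}$\quad $G'_D(x,y)\le MG_D(x,y)$ whenever $d(x,y)\le R$ and $B(x,10\,d(x,y))\subset D$.

\subsection{Dyadic shells}\label{sec:shells}
Fix $x\in V$. Let $B_i=B(x,2^i)$ for $i\ge0$ and $B_i=\emptyset$ for $i<0$. Put
\[
A_i=B_i\setminus B_{i-1},\qquad S_i=A_{i-1}\cup A_i\cup A_{i+1},\qquad D_i=B_{i+6},
\]
and, for $i\ge0$, $g_i=g_{D_i}(x,2^{i+1})$. The chain may skip most shells on its way out. We keep track of this by the numbers
\[
\rho_i=\ex{x}{B_{i-1}}(A_i),\qquad \rho'_i=\exq{x}{B_{i-1}}(A_i),\qquad \bar\rho_i=\sum_{|j-i|\le20}\rho_j.
\]
Note that $\rho_0=1$ and
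\begin{align}\label{eq:record}
\ex{x}{B_j}(A_i)\le\rho_i\qquad\text{for }j<i.
\end{align}

\begin{lemma}\label{lem:shell}
(i) If $0\le i\le m\le i+14$, then $g_m\Cp_{D_m}(S_i)\le C\bar\rho_i$.

(ii) Let $F\cap B_m=\emptyset$ and $a_i=\ex{x}{B_i}(F)$ for $i\le m$. Then $a_i$ is non-decreasing in $i$, and $\rho_ia_m\le C_H(a_m-a_{i-1})$ for $0\le i<m$.
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:reg}(i), $G_{D_m}(x,\cdot)\ge cg_m$ on $S_i$. Hence, by \eqref{eq:record},
\[
cg_m\Cp_{D_m}(S_i)\le\bP^x(T_{S_i}<\tau_{D_m})\le\ex{x}{B_{i-2}}(D_m)\le\bar\rho_i.
\]
(ii) Monotonicity follows from \eqref{eq:levy}. By \eqref{EHI}, $\ex{z}{B_m}(F)\ge a_m/C_H$ for $z\in A_i$. Apply the strong Markov property at $\tau_{B_{i-1}}$.
\end{proof}

Write $u_i=G'_{B_i}(x,\cdot)$. The point of the next estimate is that $M$ enters only through its logarithm.

\begin{lemma}\label{lem:one}
Assume $\HH{M}{R}$, $i\ge0$ and $2^{i+2}\le R$. If $\mu(S)\le a\Cp_{D_i}(S)$ for all $S\subset B_i$, then
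\[
\ip{\mu}{u_i-u_{i-1}}\le Ca\,(\rho'_i\log M+\bar\rho_i).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:levy}, $v:=u_i-u_{i-1}\le G'_{D_i}\sigma$ for a measure $\sigma$ on $A_i$ of mass $\rho'_i$. Thus \eqref{eq:cap} gives $\mu(\{v>\lambda\})\le\kappa a\rho'_i/\lambda$. Integrating over $\lambda$, we see that if $v\le CMb$ on a set $S\subset B_i$, then
\[
\ip{\mu}{v\1_S}\le ab\Cp_{D_i}(S)+Ca\rho'_i\log M.
\]
Condition $\HH{M}{R}$ applies in $D_i$ to all pairs of points of $B_{i+1}$. Together with Lemma~\ref{lem:reg}(i) it gives $v\le u_i\le CMg_i$ on $B_i\setminus B_{i-2}$ and $v\le G'_{D_i}\sigma\le CMg_i\rho'_i$ on $B_{i-2}$. Use Lemma~\ref{lem:shell}(i) for the first set and Lemma~\ref{lem:reg}(iii) for the second.
\end{proof}

\subsection{A Davies estimate}
The chain $X$ is very unlikely to cross a ball by short jumps inside a set of small capacity. The Davies method transfers this fact to $X'$ with a loss in the exponent. We compensate for the loss by taking many layers. From now on,
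\[
\theta=1/(4\kappa),\qquad n=8\lceil160\kappa\rceil.
\]

\begin{proposition}\label{prop:davies}Assume $\HH{M}{R}$ with $M$ large. Let $1\le r\le R$ and $B(y,3r)\subset D$. Let $u\ge0$ be bounded with $L'u=0$ in $B(y,r/2)$, let $\lambda\ge0$, and put $E=\{u>\lambda\}\cap B(y,r)$. If $g_D(y,r)\Cp_D(E)\le M^{-1/10}$, then
\[
u(y)\le\lambda+M^{-1}\max_{B(y,r)}u+\kappa\,G'_{B(y,r/2)}\big(\1_EJ_{r/n}u\big)(y).
\]
\end{proposition}

\begin{proof}
Write $B=B(y,r/2)$, $\ell=r/n$ and $g=g_D(y,r)$. We may assume $y\in E$. Start $X'$ at $y$ and stop it when it first leaves $E\cap B$ or makes a jump longer than $\ell$. Then $u(y)$ is the mean of $u$ at the final position. By the L\'evy system, long jumps contribute at most the last term. A short jump ends in $B(y,r)$, either at a point where $u\le\lambda$ or in $S:=E\setminus B$. It remains to show that the last event has probability at most $M^{-1}$. We may assume $\ell\ge1$ and $S\ne\emptyset$.

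\medskip

\emph{Step 1: the truncated chains.} Let $E^*=\{G_De_E>1/2\}$ and $\varphi=(2G_De_E-1)_+$. Then $\Cp_D(E^*)\le2\Cp_D(E)$ and $\cE(\varphi)\le4\Cp_D(E)$. We cut every edge of length greater than $\ell$ that has an endpoint in $B$. This means that we replace it by two edges of the same weight, joining its endpoints to a cemetery at which all functions vanish. The chains are thereby killed when they use such an edge. We mark the resulting objects by a hat. The estimate \eqref{eq:CS} and Lemma~\ref{lem:hardy} remain valid for them.

By \eqref{eq:long} and Lemma~\ref{lem:local} with $a=1$, the measure $\mu=\1_{E^*\cap B}J_\ell1$ has mass at most $2\Cp_D(E^*)$. Hence $\wh\cE(\varphi)\le\cE(\varphi)+2|\mu|\le12\Cp_D(E)$.

Let $\Phi(z)$ and $h(z)$ be the probabilities that $\wh X$ and $\wh X'$, respectively, started at $z$, hit $S$ before they are killed or leave $E^*$. It suffices to prove $h(y)\le M^{-1}$. Since $h$ is an equilibrium potential,
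\begin{align}\label{eq:energy-h}
\wh\cE'(h)\le\wh\cE'(\varphi)\le12\kappa/g.
\end{align}
To reach $S$ from $B(y,r/4)$, the chain $\wh X$ must $n/8$ times in succession leave the ball of radius $\ell$ around its current position and land in $E^*\cap B$. Indeed, each such move covers a distance of at most $2\ell$. By Lemma~\ref{lem:reg}(ii), each has probability at most $Cg\Cp_D(E^*)\le M^{-1/20}$. Therefore
\begin{align}\label{eq:Phi}
\Phi\le M^{-n/160}\qquad\text{on }B(y,r/4).
\end{align}

\emph{Step 2: the weighted estimate.} Let $W=\{\Phi>0\}=\{h>0\}$. Put $\psi=\Phi^{-\theta}$ and $f=\psi h$ on $W$, and extend both by zero. The function $(\psi-1)^2h$ is carried by $W\setminus S$, where $\wh L'h=0$. Hence $\wh\cE'(h,(\psi-1)^2h)=0$, and consequently
\[
\wh\cE'(f-h)=\sum J'(z,w)h(z)h(w)\big(\psi(z)-\psi(w)\big)^2=4\sum J'(z,w)f(z)f(w)\sinh^2(\theta t/2).
\]
Here the sums run over the uncut edges in $W$, and $t=\log(\Phi(w)/\Phi(z))$. We have $|\sinh(\theta t/2)|\le2\theta|\sinh(t/4)|$ and
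\[
8f(z)f(w)\sinh^2(t/4)\le f(z)^2(e^{t/2}-1)^2+f(w)^2(e^{-t/2}-1)^2.
\]
Lemma~\ref{lem:hardy}, applied to $\Phi$ in $W$, now gives
\[
\wh\cE'(f-h)\le4\theta^2\kappa\,\wh\cE(f)\le\tfrac14\wh\cE'(f).
\]
With \eqref{eq:energy-h} we obtain $\wh\cE'(f)\le4\wh\cE'(h)\le48\kappa/g$.

\medskip

\emph{Step 3: the pointwise bound.} Let $v=\wh G'_{E^*}(y,\cdot)\le G'_D(y,\cdot)$. By $\HH{M}{R}$ and Lemma~\ref{lem:reg}(i), $v\le\Lambda:=CMg$ on $\{r/16\le d(y,\cdot)\le r/8\}$. The truncated chain cannot reach $y$ from outside without visiting this annulus. Thus $(v-\Lambda)_+$ is carried by $B(y,r/16)$. It follows that $\nu:=-\1_{E^*}\wh L'(v\wedge\Lambda)\ge0$ is carried by $B(y,r/8)$, and that $\wh\cE'((v-\Lambda)_+,h)=0$. Using \eqref{eq:Phi}, \eqref{eq:CS} and $\theta n/160\ge2$, we find
\[
h(y)=\wh\cE'(v\wedge\Lambda,h)=\ip{\nu}{h}\le M^{-2}\ip{\nu}{f}\le M^{-2}\Lambda^{1/2}\,\wh\cE'(f)^{1/2}\le CM^{-3/2}.
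\]
This is at most $M^{-1}$ for large $M$.
\end{proof}

\section{Off-diagonal lower bound}\label{sec:lower}

In this section we derive the lower bound in \eqref{eq:green} from the upper bound. Constants may also depend on $M$ here. Call a measure $m$ on $D$ a \emph{Hardy weight} if $\ip{m}{f^2}\le\cE(f)$ for all $f$ vanishing outside $D$. For $F\ge0$ let $\|F\|_*$ be the supremum of $\ip{m}{F}$ over all Hardy weights. This functional is monotone and subadditive, and
\begin{align}\label{eq:star}
\|\1_S\|_*\le\Cp_D(S),\qquad \|f_1f_2\|_*\le\cE(f_1)^{1/2}\cE(f_2)^{1/2}
\end{align}
for $S\subset D$ and for $f_1,f_2\ge0$ vanishing outside $D$.

\begin{lemma}\label{lem:entropy}
Let $D$ be connected by edges, and let $\mu,\nu$ be non-zero measures on $D$. Put $\Phi=G_D\mu$, $\Psi=G_D\nu$ and $I=\ip{\nu}{\Phi}$. Then
\[
\ip{\nu}{G'_D\mu}\ge I\exp\big(-C\|\Phi\Psi\|_*/I\big).
\]
\end{lemma}

\begin{proof}
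We first show that for $a,b>0$, $s\in\mathbb R$ and $\kappa^{-1}\le t\le\kappa$,
\begin{align}\label{eq:elem}
t(a-b)s\le a(e^s-1)+b(e^{-s}-1)+4\kappa^2(\sqrt a-\sqrt b)^2.
\end{align}
By symmetry we may assume $a\ge b$. Put $\beta=(b+t(a-b))/a>0$. As $e^{-s}-1\ge-s$, it is enough to observe that
\[
a\beta s-a(e^s-1)\le a(\beta\log\beta-\beta+1)\le a(\beta-1)^2=(t-1)^2(a-b)^2/a\le4\kappa^2(\sqrt a-\sqrt b)^2.
\]

Let $F=G'_D\mu$ and $f=\log(F/\Phi)$ on $D$. For an edge $\{z,w\}\subset D$ take
\[
a=\Psi(z)\Phi(w),\quad b=\Psi(w)\Phi(z),\quad s=f(w)-f(z),\quad t=J(z,w)/J'(z,w).
\]
Summing over these edges, we have
\begin{align*}
\sum J(z,w)(a-b)s&=-\ip{\Psi L\Phi-\Phi L\Psi}{f}=\ip{\Psi\mu}{f}-\ip{\Phi\nu}{f},\\
\sum J'(z,w)\big(a(e^s-1)+b(e^{-s}-1)\big)&=\sum_{z\in D}\Psi(z)\Big(\frac{\Phi L'F}{F}-L'\Phi\Big)(z)\\
&=-\ip{\Psi\mu}{e^{-f}}+\cE'(\Phi,\Psi).
\end{align*}
Since $f+e^{-f}\ge0$, inequality \eqref{eq:elem} gives
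\[
-\ip{\Phi\nu}{f}\le\cE'(\Phi,\Psi)+4\kappa^3\sum J(z,w)(\sqrt a-\sqrt b)^2.
\]
On any edge, both $|\Phi(z)-\Phi(w)|\,|\Psi(z)-\Psi(w)|$ and $(\sqrt a-\sqrt b)^2$ are at most
\[
2\big(\Psi(z)+\Psi(w)\big)\big(\sqrt{\Phi(z)}-\sqrt{\Phi(w)}\big)^2+2\big(\Phi(z)+\Phi(w)\big)\big(\sqrt{\Psi(z)}-\sqrt{\Psi(w)}\big)^2.
\]
Hence $-\ip{\Phi\nu}{f}\le C\ip{m_\Phi+m_\Psi}{\Phi\Psi}\le C\|\Phi\Psi\|_*$ by Lemma~\ref{lem:hardy}. Finally apply Jensen's inequality to $\ip{\nu}{F}=\ip{\Phi\nu}{e^f}$.
\end{proof}

For point masses the exponent in Lemma~\ref{lem:entropy} need not be bounded. We therefore spread out the poles first.

\begin{lemma}\label{lem:spread}
Assume $\HH{M}{R}$ for all $R$. Let $r\ge64$ and $B(x,3r)\subset D$. There is a measure $\nu$ on $B(x,r/6)$ such that
\[
\tfrac14\le|\nu|\le1,\qquad G'_D\nu\le G'_D(x,\cdot),\qquad \|\1_{B(x,r)}G_D\nu\|_*\le C.
\]
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{sec:shells}. Choose $k$ with $2^{k+6}\le r<2^{k+7}$, and put $F=V\setminus B_k$ and $a_i=\ex{x}{B_i}(F)$. Lemma~\ref{lem:shell}(ii) gives $a_{i-1}a_i\le e^{-\rho_i/C_H}a_ia_{i+1}$ for $0\le i<k$. By \eqref{eq:levy} and $\HH{M}{R}$ we have $\exq{x}{B_j}(F)\le Ca_{j+4}$ for $0\le j\le k-5$. Since $a_{j+4}^2\le a_{j+4}a_{j+5}$ and $\rho_i\le1$, we conclude that
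\[
\exq{x}{B_j}(F)\le C_1\exp\Big(-\frac1{2C_H}\sum_{j<i\le k}\rho_i\Big),\qquad 0\le j\le k.
\]
Let $j$ be the largest index for which the right-hand side is at most $1/2$. If there is none, put $j=-1$. In both cases $\sigma=\exq{x}{B_j}$ satisfies $\sigma(B_k)\ge1/2$, and
\begin{align}\label{eq:few}
\sum_{j<i\le k}\bar\rho_i\le C.
\end{align}

For $j<i\le k$ let $\sigma_i=\1_{A_i}\sigma$. On $A_i$ we have $G'_{D_i}\sigma_i\le G'_{D_i}(x,\cdot)\le Cg_i$. Therefore $\ip{\sigma_i}{G_{D_i}\sigma_i}\le C_2g_i|\sigma_i|$. Let $\nu_i$ be the restriction of $\sigma_i$ to $\{G_{D_i}\sigma_i\le2C_2g_i\}$. Then $|\nu_i|\ge|\sigma_i|/2$, and $G_{D_i}\nu_i\le2C_2g_i$ everywhere. The measure $\nu=\sum_i\nu_i\le\sigma$ has the first two required properties.

For fixed $w$, the function $(G_D-G_{B_{i+1}})(\cdot,w)$ is non-negative and harmonic in $B_{i+1}$. By \eqref{EHI} and Lemma~\ref{lem:reg}(i),
\[
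G_D\nu_i\le Cg_i\1_{S_i}+Cg_i|\nu_i|\1_{B_{i-2}}+C_H|\nu_i|\,(G_D-G_{B_j})(x,\cdot).
\]
By \eqref{eq:star}, Lemma~\ref{lem:shell}(i) and Lemma~\ref{lem:reg}(iii), the first two terms have $*$-norm at most $C(\bar\rho_i+|\nu_i|)$. For the third term write
\[
G_D-G_{B_j}=(G_D-G_{B_k})+\sum_{j<l\le k}(G_{B_l}-G_{B_{l-1}}).
\]
Lemma~\ref{lem:reg}(ii),(iii) give $\|\1_{B(x,r)}(G_D-G_{B_k})(x,\cdot)\|_*\le C$. Lemma~\ref{lem:one}, applied with $J'=J$ and $M=2$, gives $\|(G_{B_l}-G_{B_{l-1}})(x,\cdot)\|_*\le C\bar\rho_l$. Sum over $l$ and $i$ and use \eqref{eq:few}.
\end{proof}

\begin{theorem}\label{theo:lower}
Assume $\HH{M}{R}$ for all $R$. Then $G'_D(x,y)\ge c\,G_D(x,y)$ whenever $B(x,10\,d(x,y))\subset D$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:near} we may assume $r=d(x,y)\ge64$. We may also replace $D$ by the component of $x$ with respect to edges. Let $g=g_D(x,2r)$, which is comparable to $G_D(x,y)$. Let $\nu$ and $\mu$ be the measures from Lemma~\ref{lem:spread} at $x$ and at $y$. Then
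\[
G'_D(x,y)\ge\ip{\nu}{G'_D(y,\cdot)}\ge\ip{\nu}{G'_D\mu}.
\]
In the notation of Lemma~\ref{lem:entropy}, Lemma~\ref{lem:reg}(i) gives $I\ge cg$. It also gives $\Phi\le Cg$ on $B(x,r/3)$ and $\Psi\le Cg$ on $B(y,r/3)$. Put $\pi_z=\ex{z}{B(z,r/3)}$. Outside $B(x,r/3)$ we have $\Psi\le C_HG_D(x,\cdot)=C_HG_D\pi_x$ by \eqref{EHI}, and similarly for $\Phi$. Thus
\[
\Phi\Psi\le Cg\,\1_{B(x,r)}\Psi+Cg\,\1_{B(y,r)}\Phi+C_H^2\,(G_D\pi_x)(G_D\pi_y).
\]
Lemma~\ref{lem:spread}, \eqref{eq:star} and Lemma~\ref{lem:reg}(ii) show $\|\Phi\Psi\|_*\le Cg$. Lemma~\ref{lem:entropy} completes the proof.
\end{proof}

\section{Off-diagonal upper bound}\label{sec:upper}

Constants are again independent of $M$ and $R$. The upper bound in \eqref{eq:green} results from the scheme
\begin{align}\label{eq:scheme}
\HH{M}{1}\hookrightarrow\HH{M}{2}\hookrightarrow\HH{M}{4}\hookrightarrow\HH{M}{8}\hookrightarrow\cdots
\end{align}
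for one fixed large $M$. The first condition holds by Lemma~\ref{lem:near}. Each implication is an application of the following lemma.

\begin{lemma}\label{lem:improve}
If $\HH{M}{R}$ holds and $M$ is large, then $\HH{CM^{3/4}}{2R}$ holds.
\end{lemma}

Its proof needs an estimate for long jumps in which only a small power of $M$ is lost. Put $\eta=2^{-22}$.

\begin{proposition}\label{prop:exit}
Assume $\HH{M}{R}$ with $M$ large. For $x\in V$, $\eta^{-1}\le s\le R$ and $w\notin B(x,s)$,
\[
\exq{x}{B(x,\eta s)}(w)\le M^{1/4}\,\ex{x}{B(x,s)}(w).
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:exit}}
We use the notation of Section~\ref{sec:shells}. The main step is to show that $X'$ does not stop in many more shells than $X$.

\begin{lemma}\label{lem:records}
Assume $\HH{M}{R}$ with $M$ large. Let $I=\{j,\dots,k\}$ with $j\ge0$ and $2^{k+8}\le R$. Then
\[
\sum_{i\in I}\rho'_i\le C+CM^{1/8}\sum_{i\in I}\bar\rho_i.
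\]
\end{lemma}

\begin{proof}
Let $\delta=M^{-1/8}$. Going from left to right, split $I$ into intervals, closing each one as soon as its sum of the $\bar\rho_i$ exceeds $\delta$. This gives at most $1+\delta^{-1}\sum_I\bar\rho_i$ intervals, and each has sum at most $\delta$ once its last index is removed. Since $\rho'_i\le1$, it suffices to prove $\sum_I\rho'_i\le C$ under the assumption
\begin{align}\label{eq:run}
\sum_{i\in I}\bar\rho_i\le\delta.
\end{align}
This assumption forces $j>20$.

\medskip

\emph{Step 1: shells are entered by long jumps.} Fix $i\in I$ and $y\in A_i$, and let $\ell_i=2^{i-2}/n$. We apply Proposition~\ref{prop:davies} with $r=2^{i-2}$, $D=D_i$, $u=u_{i+6}$ and $\lambda=0$. This is allowed because $B(y,r)\subset S_i$, $g_{D_i}(y,r)\le Cg_i$ and $g_i\Cp_{D_i}(S_i)\le C\delta$. As $u\le CMg_i$ on $S_i$, we obtain
\[
u_{i+6}(y)\le Cg_i+\kappa\,G'_{D_i}\big(\1_{S_i}J_{\ell_i}u_{i+6}\big)(y).
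\]
Sum this against the equilibrium measure $e'$ of $A_i$ in $D_i$ for $J'$. We have $\rho'_i\le\ip{e'}{u_{i+6}}$, $G'_{D_i}e'\le1$ and $g_i|e'|\le C\bar\rho_i$. By the symmetry of $J$,
\[
\rho'_i\le C\bar\rho_i+\kappa\ip{\mu_i}{u_{i+6}},\qquad\text{where }\mu_i=J_{\ell_i}\1_{S_i}.
\]
The sets $S_i$, $i\in I$, lie outside $B_{j-2}$, and each point belongs to at most three of them. So \eqref{eq:levy} gives $\sum_I\ip{\mu_i}{u_{j-2}}\le3\kappa$. Telescoping $u_{i+6}-u_{j-2}$, we arrive at
\begin{align}\label{eq:sumrho}
\sum_{i\in I}\rho'_i\le C+\kappa\sum_{l=j-1}^{k+6}\ip{\nu_l}{u_l-u_{l-1}},\qquad\text{where }\nu_l=\1_{B_l}\sum_{i\in I,\ i\ge l-6}\mu_i.
\end{align}

\emph{Step 2: these jumps are rare for $X$.} We claim that $G_{D_l}\nu_l\le C\delta$ on $B_l$. If $i\ge l+8$, then $S_i\cap D_l=\emptyset$. For $z\in B_l$, \eqref{eq:levy}, \eqref{EHI} and \eqref{eq:record} give
\[
G_{D_l}\mu_i(z)\le\ex{z}{D_l}(S_i)\le C_H\,\ex{x}{D_l}(S_i)\le C_H\bar\rho_i.
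\]
By \eqref{eq:run}, these indices contribute at most $C_H\delta$ in total.

There remain the indices $i\in I$ with $l-6\le i\le l+7$. Put $m=l+7$. Then $B_l\cup S_i\subset B_{m+1}$, and $g_m\Cp_{D_m}(S_i)\le C\delta$ by Lemma~\ref{lem:shell}(i). We use Lemma~\ref{lem:local} twice, with $o=x$, $r=2^{m+1}$, $D=D_m$ and $s=\ell_i/2$. First, by \eqref{eq:long} it applies to $\1_{S_i}J_{\ell_i}1$ with $a=1$. Hence
\[
|\mu_i|=|\1_{S_i}J_{\ell_i}1|\le2\Cp_{D_m}(S_i)\le C\delta/g_m.
\]
Second, by \eqref{eq:long} and Lemma~\ref{lem:reg}(ii),
\[
G_{B(z,s)}\mu_i(z)\le\ex{z}{B(z,s)}(S_i)\le C\delta\qquad\text{for }z\in B_l.
\]
The first assertion of Lemma~\ref{lem:local} now yields $G_{D_m}(\1_{B_l}\mu_i)\le C\delta$. Since $D_l\subset D_m$, the claim follows.

\medskip

\emph{Step 3: absorption.} By Step 2 and \eqref{eq:cap}, Lemma~\ref{lem:one} applies to $\nu_l$ with $a=C\delta$. The sum in \eqref{eq:sumrho} has only seven indices outside $I$. Therefore
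\[
\sum_{i\in I}\rho'_i\le C+C\delta\log M\,\Big(1+\sum_{i\in I}\rho'_i\Big).
\]
For large $M$ we have $C\delta\log M\le1/2$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exit}]
Choose $k\ge0$ with $\eta s\le2^k<2\eta s$. Then $B_{k+21}\subset B(x,s)$ and $2^{k+8}\le R$. Put $\mu=J(\cdot,w)$ and $a_i=\ex{x}{B_i}(w)$ for $i\le k+21$. For $0\le i\le k$ and $z\in B_i$, \eqref{EHI} gives $G_{D_i}\mu(z)=\ex{z}{D_i}(w)\le C_Ha_{i+6}$. By \eqref{eq:levy}, \eqref{eq:cap} and Lemma~\ref{lem:one},
\[
\exq{x}{B(x,\eta s)}(w)\le\kappa\ip{\mu}{u_k}\le C\sum_{i=0}^ka_{i+6}\,(\rho'_i\log M+\bar\rho_i).
\]
The sequence $(a_i)$ is non-decreasing, so each set $\{0\le i\le k:a_{i+6}>t\}$ is an interval. Applying Lemma~\ref{lem:records} to it and integrating over $0<t<a_{k+6}$, we get
\[
\sum_{i=0}^ka_{i+6}\,\rho'_i\le Ca_{k+6}+CM^{1/8}\sum_{i=0}^ka_{i+6}\,\bar\rho_i.
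\]
Lemma~\ref{lem:shell}(ii) with $m=i+21$ gives $a_{i+6}\,\bar\rho_i\le41C_H(a_{i+21}-a_{i-21})$. The last sum therefore telescopes and is at most $Ca_{k+21}$. Altogether,
\[
\exq{x}{B(x,\eta s)}(w)\le CM^{1/8}(\log M)\,a_{k+21}\le M^{1/4}\,\ex{x}{B(x,s)}(w)
\]
for large $M$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:improve}}
Let $r=d(x,y)\le2R$ and $B(x,10r)\subset D$. By Lemma~\ref{lem:near} we may assume $r\ge20n/\eta$. Put
\[
g=g_D(x,2r),\qquad s=r/10,\qquad \ell=s/n.
\]
Since $g$ is comparable to $G_D(x,y)$, we have to prove $G'_D(x,y)\le CM^{3/4}g$. For $z\in B(x,3r/2)$ write
\[
v_z=G'_D(z,\cdot),\qquad b_z=B(z,\eta\ell/2),\qquad \pi_z=\ex{z}{B(z,\ell/2)}.
\]
Lemma~\ref{lem:reg}(ii) gives $G_D\pi_z\le Cg$ on $B(x,2r)$ and $\ip{\pi_z}{G_D\pi_z}\le Cg$. From $\HH{M}{R}$ and Proposition~\ref{prop:exit} we obtain, with $\Lambda=CMg$,
\begin{align}\label{eq:input}
v_z\le\Lambda\ \text{ on }B(z,s)\setminus b_z,\qquad \exq{z}{b_z}\le M^{1/4}\pi_z\ \text{ outside }B(z,\ell/2).
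\end{align}

\emph{Step 1: a decomposition at the pole.} By \eqref{eq:input}, the chain $X'$ killed on leaving $\{v_z>\Lambda\}$ survives its first exit from $b_z$ only if it lands outside $B(z,\ell/2)$. So \eqref{eq:trunc} and the strong Markov property give
\begin{align}\label{eq:pole}
v_z\le v_z\wedge\Lambda+G'_{b_z}(z,\cdot)+M^{1/4}G'_D\pi_z.
\end{align}
Let $z,w\in B(x,3r/2)$ with $d(z,w)>\ell$. We sum \eqref{eq:pole} against $\pi_w$. By \eqref{eq:CS},
\[
\ip{\pi_w}{v_z\wedge\Lambda}\le C(g\Lambda)^{1/2}\le CM^{1/2}g.
\]
The Cauchy--Schwarz inequality for $G'_D$ gives $\ip{\pi_w}{G'_D\pi_z}\le Cg$. For the middle term let $f=G_{B(w,\ell/2)}(w,\cdot)$. This function vanishes on $B(z,\ell/2)$, and $\pi_w=Jf$ there. By \eqref{eq:levy} and \eqref{eq:input},
\[
G'_{b_z}\pi_w(z)\le\kappa\ip{\exq{z}{b_z}}{f}\le\kappa M^{1/4}\ip{\pi_z}{f}\le\kappa M^{1/4}G_D\pi_z(w)\le CM^{1/4}g.
\]
This proves the first of the two bounds
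\begin{align}\label{eq:two}
\ip{\pi_w}{v_z}\le CM^{1/2}g,\qquad v_z(w)\le CMg.
\end{align}
For the second, evaluate \eqref{eq:pole} at $w$ and apply the first bound to $G'_D\pi_z(w)=\ip{\pi_z}{v_w}$.

\medskip

\emph{Step 2: the estimate at $y$.} Let $u=v_x$, $\lambda=M^{1/2}g$ and $E=\{u>\lambda\}\cap B(y,s)$. By \eqref{eq:cap}, $\Cp_D(E)\le\kappa/\lambda$. Also $g_D(y,s)\le Cg$. Thus Proposition~\ref{prop:davies} applies with radius $s$. Since $u\le CMg$ on $B(y,s)$ by \eqref{eq:two}, it gives
\begin{align}\label{eq:final}
G'_D(x,y)\le CM^{1/2}g+\kappa\ip{\mu}{v},\qquad \mu=\1_EJ_\ell u,\quad v=G'_{B(y,s/2)}(y,\cdot).
\end{align}
By \eqref{eq:long} and \eqref{eq:two}, Lemma~\ref{lem:local} applies to $\mu$ with $a=CM^{1/2}g$. It yields $|\mu|\le C$ and $G_D\mu\le CM^{1/2}g$.

By \eqref{eq:input}, $\{v>\Lambda\}\subset b_y$. Hence $v\le v\wedge\Lambda+G'_{b_y}(y,\cdot)$ by \eqref{eq:trunc}. For the first part, \eqref{eq:CS} gives
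\[
\ip{\mu}{v\wedge\Lambda}\le C\big(M^{1/2}g\,\Lambda\big)^{1/2}\le CM^{3/4}g.
\]
A jump longer than $\ell$ that starts in $b_y$ ends outside $B(y,\ell/2)$. So \eqref{eq:levy}, \eqref{eq:input} and \eqref{eq:two} give
\[
G'_{b_y}\mu(y)\le\kappa M^{1/4}\ip{\pi_y}{u}\le CM^{3/4}g.
\]
Inserting both bounds into \eqref{eq:final} proves Lemma~\ref{lem:improve}.\qed

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{theo:green}]
Fix $M$ so large that $\HH{M}{1}$ holds, Lemma~\ref{lem:improve} applies, and $CM^{3/4}\le M$ for the constant $C$ of that lemma. By \eqref{eq:scheme}, $\HH{M}{R}$ holds for all $R$. This is the upper bound. The lower bound is Theorem~\ref{theo:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $B=B(x,r)$ and $D=B(x,21r)$, so that \eqref{eq:green} holds for all pairs of points of $B$. Let $h\ge0$ satisfy $L'h=0$ in $D$, and put
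\[
h_0(z)=\bE^z\big[h(X'_{T_B});\,T_B<\tau_D\big],\qquad f=h-h_0.
\]
Then $f\ge0$ by optional stopping, and $f=0$ on $B$. The function $h_0$ vanishes outside $D$. It satisfies $L'h_0=0$ in $D\setminus B$ and $-L'h_0=L'f=J'f$ in $B$. Therefore
\[
h=G'_D(\1_BJ'f)\qquad\text{on }B.
\]
Consider $h_1=G_D(\1_BJf)+f$. By \eqref{eq:green} and \eqref{eq:comp}, $h_1$ is comparable to $h$ on $B$. Moreover, $h_1\ge0$ on $V$ and $Lh_1=-Jf+Jf=0$ in $B$. Applying \eqref{EHI} to $h_1$, we obtain
\begin{align}\label{eq:ratio}
\max_{B(x,r/2)}h\le C\min_{B(x,r/2)}h.
\end{align}

Now let $h\ge0$ satisfy $L'h=0$ in $B(x,2r)$, and let $y\in B(x,r)$. If $r\ge42$, we apply \eqref{eq:ratio} with $r/21$ in place of $r$ at no more than $85$ points of a geodesic from $x$ to $y$. If $r<42$, we use \eqref{P} for $J'$ along this geodesic. In both cases $C^{-1}h(x)\le h(y)\le Ch(x)$, which proves \eqref{EHI} for $J'$.
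\end{proof}

\end{document}
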